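# Entropy and nonlinear stability of closed thermal equilibria of self-gravitating causal viscous fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Einstein equations coupled to a barotropic viscous fluid of Bemfica–Disconzi–Noronha–Kovtun type with small mean free path. We show that the dynamics near a spatially compact thermal equilibrium, static or rotating, is governed by the second variation of the total entropy. The number of growing modes equals the number $m$ of directions in which the entropy increases. If the equilibrium is non-degenerate, there is a Lipschitz manifold of data of codimension $m$ whose developments are future complete and converge to it exponentially. All other nearby data move away from thermal equilibrium by a fixed amount. No symmetry is assumed. For the Einstein static universe with squared sound speed above $1/5$ the codimension is one, so Eddington's instability is the only one, also for the nonlinear equations.

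## 1 Introduction and main result

We study a viscous fluid moving in its own gravitational field and determine which small perturbations of a thermal equilibrium return to it. The unknowns are a metric $g$ of signature $(-+++)$ and a future timelike vector field $\psi=u/\theta$, where $u$ is the unit velocity and $\theta$ the temperature. The equations are

$$G(g)+\Lambda g=T:=T_0+\varepsilon T_1,\qquad \operatorname{div}T=0,\tag{1.1}$$

$$T_0=w\,u\otimes u+p\,g,\qquad T_1=w\big(a\,e\,(c_s^{-2}u\otimes u+g^\perp)+2b\,u\odot q-2\eta\sigma-\zeta\Theta g^\perp\big).$$

Here $\odot$ is the symmetrized product, $g^\perp=g+u\otimes u$, and $\sigma,\Theta$ are the shear and expansion of $u$. Further,

$$e=\nabla_u\ln\theta+c_s^2\Theta,\qquad q=\nabla_uu+g^\perp\nabla\ln\theta .$$

The pressure $p(\theta)$ is smooth, with $w=\theta p'>0$ and $c_s^2=p'/(\theta p'')\in(0,1)$. The viscosities $\eta,\zeta$ and the frame coefficients $a,b$ are smooth positive functions of $\theta$, and $\varepsilon>0$ scales the mean free path. This is the barotropic causal first-order theory of [2, 3, 10, 21]. The quantities $e,q,\sigma,\Theta$ are the components of $S=\frac12\mathcal L_\psi g$:

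$$\theta S(u,u)=e-c_s^2\Theta,\qquad 2\theta S(u,\cdot)^\perp=q,\qquad \theta S^\perp=\sigma+\tfrac13\Theta g^\perp .$$

In particular $T_1=T_1(S)$ is linear in $S$. We measure tensors with the Riemannian metric $g+2u\otimes u$.

Let $\Sigma$ be a closed connected 3-manifold. A *closed thermal equilibrium* is a smooth $t$-independent solution $(\bar g,\bar\psi)$ on $\mathbb R\times\Sigma$ with $\bar\psi=\partial_t$ and spacelike slices $\Sigma_t$. It has $S=0$ and solves (1.1) for every $\varepsilon$.

Cauchy data are quadruples $D=(\gamma,K,\psi,\nabla_n\psi)$ on $\Sigma$. Here $n$ is the future unit normal, $\gamma$ the induced metric and $K=\frac12\mathcal L_n\gamma$, and vectors are split into normal and tangential parts. With

$$E=\tfrac12\big(R_\gamma-|K|^2+(\operatorname{tr}K)^2\big)-\Lambda,\qquad J=\operatorname{div}K-d\operatorname{tr}K,$$

the constraints read $(E,J)=T(n,\cdot)$. Near the equilibrium data $\bar D$ they define a smooth submanifold $\mathcal C^s$ of $H^{s+1}\times H^s\times H^{s+1}\times H^s$ (Section 4).

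For *any* pair $(\gamma,K)$ near $(\bar\gamma,\bar K)$ there is exactly one perfect fluid state $\psi_*=u_*/\theta_*$ near $\bar\psi$ with $T_0(n,\cdot)=(E,J)$. Its total entropy is

$$\mathcal S(\gamma,K)=\int_\Sigma p'(\theta_*)\,|g(u_*,n)|\,d\mu_\gamma .$$

The equilibrium is a critical point of $\mathcal S$. Let $Q=-\mathcal S''$, a quadratic form on smooth pairs $(\gamma',K')$, and let $m$ be its Morse index, the maximal dimension of a subspace on which it is negative definite. The gauge directions, that is, the variations induced by $\mathcal L_X\bar g$, lie in the radical of $Q$. We call the equilibrium *non-degenerate* if they exhaust the radical. Neither $m$ nor non-degeneracy depends on the dissipation coefficients.

**1.1 Theorem.** *Let $s\ge3$ be an integer, let $(\bar g,\bar\psi)$ be a closed thermal equilibrium, and assume condition (F) of Section 3. Then $m<\infty$. There is $\varepsilon_0>0$ such that for each $\varepsilon\in(0,\varepsilon_0]$ the following holds with some $c,C>0$.*

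*If the equilibrium is non-degenerate, then a neighbourhood $\mathcal U$ of $\bar D$ in $\mathcal C^s$ contains a Lipschitz submanifold $\mathcal W\ni\bar D$ of codimension $m$ with these properties.*

*(i) Every $D\in\mathcal W$ has a future causally geodesically complete development $(g,\psi)$ on $[0,\infty)\times\Sigma$ with*

$$\|(g-\bar g,\psi-\bar\psi)(t)\|_{H^{s+1}}+\|\partial_t(g,\psi)(t)\|_{H^s}\le Ce^{-ct}\|D-\bar D\| .\tag{1.2}$$

*(ii) Every $D\in\mathcal U\setminus\mathcal W$ has a future development which contains a point where $|S|\ge c$.*

*Without the assumption of non-degeneracy:*

*(iii) If $m\ge1$, there are data arbitrarily close to $\bar D$ in $\mathcal C^s$ for which the conclusion of (ii) holds.*

Condition (F) makes the fluid strictly causal and linearly stable in flat space. It holds whenever $a$ and $b$ are large. Since $|S|$ is a scalar, the alternative between (i) and (ii) does not depend on a gauge.

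**1.2 Corollary.** *Let the equilibrium be an Einstein static universe on $\mathbb S^3$ with $c_s^2>1/5$. Then it is non-degenerate and $\mathcal W$ is a hypersurface. Data off $\mathcal W$ evolve to a Cauchy surface on which the fluid expands everywhere or contracts everywhere.*

The starting point of this work is Sroczinski's theorem [27], which builds on [11]. It gives nonlinear stability of homogeneous states for these fluids on the fixed Minkowski space; shock profiles are treated in [28]. For the coupled system, causality and local well-posedness are known [2, 3, 4]; see [24] for a recent account. Linear modes of viscous stars have also been studied, for example in [6]. Stability theorems for the Einstein–Euler system such as [5, 26] concern expanding space-times. We know of no earlier nonlinear asymptotic stability theorem without symmetry for a stationary self-gravitating relativistic fluid.

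The link between thermodynamic and dynamical stability of relativistic fluids was developed at the linear level by Lindblom and Hiscock [23] and by Green, Schiffrin and Wald [14]. Counting the growing modes of a damped system by a Morse index goes back to Kelvin, Tait and Chetaev. For Newtonian viscous stars such a count was obtained by Cheng, Lin and Wang [7], with nonlinear results in [8, 31]. The Einstein universe was found to be unstable by Eddington [9]. Its inhomogeneous perfect fluid modes are neutrally stable for $c_s^2>1/5$ [17, 13, 1], and Gibbons [13] derived this threshold from the entropy.

There are two main difficulties. First, the high frequencies of the *metric* have to decay. We show that Hawking's viscous absorption of gravitational waves [18] yields a nonlinear damping estimate, once gauge modes and constraint violations are damped as in [15, 19]. Second, (1.1) has no H-theorem, because its entropy production is indefinite [12]. We prove that on solutions of the linearized equations the terms of the wrong sign are small, uniformly over all frequencies.

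The proof needs small $\varepsilon$ and $\zeta>0$. It does not treat free boundaries, and it does not follow a solution after it has left the equilibrium.

Section 2 provides the general tools. Section 3 establishes the dissipativity of (1.1) and counts its growing modes. Theorem 1.1 is proved in Section 4, and Section 5 treats static examples, including Corollary 1.2.

## 2 Results on hyperbolic operators

### 2.1 Notation and setting

Fix a density $dx$ on $\Sigma$ and a Euclidean vector bundle, complexified when necessary. We write $\|\cdot\|_l$ for the $H^l$ norm, $\langle D\rangle=(1+\nabla^*\nabla)^{1/2}$, and $\Psi^l$ for the classical pseudo-differential operators of order $l$. The value of a Hermitian form $B$ on $v$ is $B[v]$.

Consider systems

$$\partial_t^2\varphi=B^{0j}(x,\varphi)\nabla_j\partial_t\varphi+B^{jk}(x,\varphi)\nabla_j\nabla_k\varphi+f(x,\varphi,\partial\varphi,\mathcal K\varphi,\partial\mathcal K\varphi)\tag{2.1}$$

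with smooth coefficients, $f(x,0)=0$ and a fixed $\mathcal K\in\Psi^{-1}$. For $W=(\langle D\rangle\varphi,\partial_t\varphi)$ this becomes

$$\partial_tW=LW+A(\varphi)W+f_2(W).$$

Here $L\in\Psi^1$ is the linearization at $0$, and $f_2$ is of order zero and at least quadratic. The operator $A(\varphi)$ is a finite sum of fixed first-order operators multiplied by smooth functions of $(x,\varphi)$ vanishing at $\varphi=0$. We assume:

**(H)** For $\varphi$ near $0$ and $\xi\ne0$, the principal symbol of $L+A(\varphi)$ is diagonalizable, with eigenvalues $i\lambda_j(x,\varphi,\xi)\in i\mathbb R\setminus\{0\}$ of constant multiplicities.

Denote the eigenprojections by $\pi_j$. Under (H) the system is symmetrizable. Hence for $s\ge3$ small $H^s$ data have unique local solutions, which continue while the $H^s$ norm stays small and depend continuously on the data in $L^2$ [29, Chapter 5].

Let $\Phi$ be a real local solution of $\partial_t\Phi=\lambda_j(x,0,d_x\Phi)$ with $d_x\Phi\ne0$. Geometrical optics [22] gives formal solutions $e^{i\omega\Phi}(\hat W+O(\omega^{-1}))$ of $\partial_tW=LW$, where $\hat W|_{t=0}$ is any compactly supported section of the range of $\pi_j$. Our second assumption is a damping condition along rays, in the spirit of [25].

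**(D$_\infty$)** There are $c>0$ and smooth positive Hermitian forms $G_j(x,\xi)$ on the ranges of $\pi_j(x,0,\xi)$, homogeneous of degree $0$, such that $I(t)=\int G_j(x,d_x\Phi)[\hat W]\,dx$ satisfies $I'\le-cI$ for all these formal solutions.

### 2.2 A damping estimate

The energy below follows the construction in [27, Section 4].

**2.1 Proposition.** *Assume (H) and (D$_\infty$).*

*(i) For $l\in\mathbb Z$ there is an invariant splitting $H^l=\mathcal X_-\oplus\mathcal X_0\oplus\mathcal X_+$, with projections independent of $l$. On $\mathcal X_-$ the group $e^{tL}$ decays exponentially as $t\to\infty$. The spaces $\mathcal X_0,\mathcal X_+$ are finite-dimensional and are spanned by smooth generalized eigenvectors with $\operatorname{Re}\lambda=0$ and $\operatorname{Re}\lambda>0$, respectively.*

*(ii) Let $W,\tilde W$ be solutions with $H^s$ norms at most $r$, where $r$ is small. Let $(V,l)$ be $(W,s)$ or $(W-\tilde W,0)$. There is a quadratic form $\mathcal N_l$, depending on $\varphi$ and uniformly equivalent to $\|\cdot\|_l^2$, such that*

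$$\tfrac d{dt}\mathcal N_l(V)\le-c\|V\|_l^2+C\|V\|_{l-1}^2,\qquad \|\partial_tV-LV\|_{l-1}\le Cr\|V\|_l .\tag{2.2}$$

*Proof.* Take $\Pi_j\in\Psi^0$ with principal symbol $\pi_j(x,0,\xi)$. Replacing it by $3\Pi_j^2-2\Pi_j^3$ gives $\Pi_j^2-\Pi_j\in\Psi^{-2}$. Commuting this relation with $L$ shows that the principal symbol of $[L,\Pi_j]\in\Psi^0$ is off-diagonal with respect to $\pi_j$. The eigenvalues are separated, so an off-diagonal correction of order $-1$ achieves $[L,\Pi_j]\in\Psi^{-1}$ and keeps $\Pi_j^2-\Pi_j\in\Psi^{-2}$. Then

$$L_j=\Pi_jL+i\operatorname{Op}(\lambda_j)(1-\Pi_j)$$

has the scalar principal symbol $i\lambda_j$, and $\Pi_jL-L_j\Pi_j\in\Psi^{-1}$.

Extend $G_j$ to a positive form on the whole fibre, quantize it symmetrically, and put

$$\mathcal G=\sum_j\Pi_j^*\operatorname{Op}(G_j)\Pi_j+C\langle D\rangle^{-2}.$$

For large $C$ this is positive definite. By the above, $\mathcal GL+L^*\mathcal G\in\Psi^0$ has a principal symbol of the form $\sum\pi_j^*n_j\pi_j$. Insert a formal solution into the time integral of $\frac d{dt}\langle\mathcal GW,W\rangle$ and let $\omega\to\infty$. This gives $I'(0)=\int n_j(x,d_x\Phi)[\hat W]\,dx$. The initial phase and amplitude are arbitrary, so $n_j\le-cG_j$ on the range of $\pi_j$. Gårding's inequality yields

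$$2\operatorname{Re}\langle\mathcal GLV,V\rangle\le-c\|V\|_0^2+C\|V\|_{-1}^2 .\tag{2.3}$$

Thus $L$ is a compact perturbation of the generator of an exponentially decaying semigroup on $L^2$. By Duhamel's formula the essential growth bound of $e^{tL}$ is negative, which gives the splitting for $l=0$. Since $\lambda_j\ne0$, $L$ is elliptic. Its generalized eigenvectors are therefore smooth, and for large $\mu$ the operator $M=L-\mu$ is an isomorphism $H^{l+1}\to H^l$ commuting with $L$. This proves (i).

For (ii), set

$$G^l_\varphi=\sum_j\big(\lambda_j(x,0,\xi)/|\xi|\big)^{2l}\,\pi_j(x,\varphi(x),\xi)^*G_j\,\pi_j(x,\varphi(x),\xi),$$

$$\mathcal N_l(V)=\langle\mathcal GM^lV,M^lV\rangle+\operatorname{Re}\big\langle\operatorname{Op}(G_\varphi^l-G_0^l)\langle D\rangle^lV,\langle D\rangle^lV\big\rangle .$$

As a form in $\langle D\rangle^lV$ this has the principal symbol $G^l_\varphi$, which symmetrizes $L+A(\varphi)$. The part of $\frac d{dt}\mathcal N_l$ that does not involve $\varphi$ is controlled by (2.3), applied to $M^lV$. In the remaining part the symbols of order one cancel. By the calculus for homogeneous symbols of class $C^1$ in $x$ [29, Chapter 4], it is bounded by $Cr\|V\|_l^2$. The same bound holds, by the product and commutator estimates in Sobolev spaces, for the contributions of $\partial_tG^l_\varphi$, $[\langle D\rangle^l,A(\varphi)]$, $f_2$ and $(A(\varphi)-A(\tilde\varphi))\tilde W$. For $l=s$ one first mollifies, as usual. The second inequality in (2.2) is a product estimate. ∎

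### 2.3 The stable manifold

We write $W_\pm$ for the components of $W$ in $\mathcal X_\pm$.

**2.2 Proposition.** *Assume in addition that $\mathcal X_0=0$. There is a map $\Xi$ from a neighbourhood of $0$ in $\mathcal X_-\subset H^s$ to $\mathcal X_+$, with $\Xi(0)=0$ and*

$$\|\Xi(U)-\Xi(\tilde U)\|_s\le C(\|U\|_s+\|\tilde U\|_s)\|U-\tilde U\|_0,\tag{2.4}$$

*such that the following holds for small $\rho>0$ and $\|W(0)\|_s\le\rho^2$.*

*(i) If $W_+(0)=\Xi(W_-(0))$, the solution is global and $\|W(t)\|_s\le Ce^{-ct}\|W(0)\|_s$.*

*(ii) Otherwise there is $t_*$ with $\|W_+(t_*)\|_s\ge c\rho$, the solution satisfies $\|W\|_s\le C\rho$ on $[0,t_*+1]$, and*

$$\|W(t_*+\tau)-e^{\tau L}W_+(t_*)\|_{s-1}\le C\rho^2\qquad(0\le\tau\le1).$$

*Proof.* For $(V,l)$ as in Proposition 2.1 put

$$x=\int_0^\infty\|e^{\tau L}V_-\|_{l-1}^2d\tau+\delta\mathcal N_l(V),\qquad y=\int_{-\infty}^0\|e^{\tau L}V_+\|_0^2d\tau .$$

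By (2.2),

$$x'\le-(1-C\delta)\|V_-\|^2_{l-1}-(c\delta-Cr)\|V\|_l^2+C\delta y,\qquad y'\ge\|V_+\|_0^2-Cr\|V\|_l^2 .$$

Choosing first $\delta$ and then $r$ small, we obtain $x\simeq\|V\|_l^2$ and

$$x'\le-2c_1x+c_1y,\qquad y'\ge2c_1y-c_1x,\qquad x\le C\|V_-\|_l^2+\tfrac12y .$$

So the region $y>x$ is forward invariant and $y'\ge c_1y$ on its closure, while $x'\le-c_1x$ where $y\le x$. In particular $x(t)\le\max(x(0),\sup_{[0,t]}y)$.

Take $l=s$, fix a small $\rho_0$, and let $W_-(0)=U$ with $C\|U\|_s^2\le\rho_0^2/2$. Let $W_+(0)$ range over the ball $y(0)\le\rho_0^2$. While $y\le\rho_0^2$ we have $x\le\rho_0^2$, so the solution continues, and $y'>0$ when $y=\rho_0^2$. If every one of these solutions reached $y=\rho_0^2$, the exit point would define a continuous retraction of the ball onto its boundary. This is impossible (Ważewski's argument). Hence one solution remains in the ball for all time. It cannot enter $y>x$, so $\|W(t)\|_s\le Ce^{-ct}\|U\|_s$. If $\mathcal X_+=0$ this conclusion is immediate.

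The difference $V$ of two such solutions is bounded. So it too satisfies $y\le x$, now with $l=0$, and $\|V(t)\|_0\le Ce^{-ct}\|V_-(0)\|_0$. Therefore $\Xi(U):=W_+(0)$ is unique. The formula

$$V_+(0)=-\int_0^\infty e^{-tL}(\partial_tV-LV)_+\,dt$$

and (2.2) give (2.4).

A solution starting off the graph reaches $y=\rho_0^2$. Let $t_*$ be the first time at which $y=\rho^2$. Then $\|W\|_s\le C\rho$ up to $t_*+1$. Duhamel's formula and (2.2) give $\|W_-(t_*)\|_{s-1}\le C\rho^2$, and then (ii). ∎

### 2.4 A semi-classical estimate

We now work on $\mathbb R\times\Sigma$, with a $t$-independent connection $\nabla$ and the space-time $L^2$ norm $\|\cdot\|$. We use the semi-classical calculus [30] with parameter $\hbar$ in finitely many charts $\mathbb R\times U_i$. All symbols are independent of $t$, so its estimates are uniform. By $O_N(f)$ we denote an expression $\sum_{j\le N}A_j(\hbar\nabla)^jf$ whose coefficients are independent of $t$ and bounded in $C^\infty$. Let $\chi_r(\xi)=\chi(|\xi|/r)$, where $0\le\chi\le1$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

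**2.3 Lemma.** *Let $P(x,\xi)$ range over a compact set of smooth $t$-independent scalar polynomials of degree $N$ on $T^*(\mathbb R\times\Sigma)$. Suppose that the part of degree $N$ is real and has no real zero $\xi\neq0$ in common with the imaginary part of the part of degree $N-1$. Suppose also that $P\ne0$ for real $|\xi|\ge r$. If $f,f_k\in C_c^\infty$ and $P(x,-i\hbar\nabla)f=\sum_kO_{N-1}(f_k)$, then for small $\hbar$*

$$\|f\|\le C\sum_k\|f_k\|+2\|\operatorname{Op}_\hbar(\chi_r)f\| .$$

*If $r=0$, the last term is omitted.*

*Proof.* Write $A=\langle\xi\rangle^{1-N}P=A_1+iA_0$ with real symbols $A_j$ of order $j$. Then $\|\operatorname{Op}_\hbar(A)f\|\le C\sum\|f_k\|+C\hbar\|f\|$. As a variant of Leray's multiplier take $B=\langle\xi\rangle^{-2}A_1+iA_0$, which has order zero. The hypotheses give

$$\operatorname{Re}(\bar BA)=\langle\xi\rangle^{-2}A_1^2+A_0^2\ge c\quad\text{for }|\xi|\ge r .$$

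The quantization of a real symbol of order one is symmetric up to $O(\hbar)$ on $L^2$. Hence $\operatorname{Im}(\bar BA)$ contributes $O(\hbar)\|f\|^2$ to $\operatorname{Re}\langle\operatorname{Op}_\hbar(A)f,\operatorname{Op}_\hbar(B)f\rangle$. Gårding's inequality for the symbol $c^{-1}\operatorname{Re}(\bar BA)+\chi_r^2\ge1$ now gives

$$\tfrac12\|f\|^2\le C\|\operatorname{Op}_\hbar(A)f\|\|f\|+\|\operatorname{Op}_\hbar(\chi_r)f\|^2+C\hbar\|f\|^2 ,$$

which implies the claim. ∎

## 3 Dissipativity

From now on $\varphi=(h,v)=(g-\bar g,\psi-\bar\psi)$, and $dt\,dx$ is the volume element of $\bar g$. We identify vectors and covectors by the metric. In linearized equations all coefficients are those of the equilibrium, and $S$ stands for

$$S(\varphi)=\tfrac12\partial_th+\nabla\odot v .$$

A vector field $X$ generates the pure gauge perturbation $\varphi_X=(\mathcal L_X\bar g,-\partial_tX)$. Note that $S(\varphi_X)=0$ and

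$$\partial_t\varphi+\varphi_v=(2S(\varphi),0).\tag{3.1}$$

### 3.1 The dispersion relation

For a complex covector $z$ let $\tau=z(u)$, let $y$ be its part orthogonal to $u$, and let $y^2=y\cdot y$. With $\tilde\eta=\frac43\eta+\zeta$ put

$$P_T=b\tau^2+\tau-\eta y^2,$$

$$P_L=(\tau^2-c_s^2y^2)\big((1+a\tau)(1+b\tau)-abc_s^2y^2\big)-\tilde\eta y^2\big(\tau+a\tau^2+bc_s^2y^2\big).$$

We write $P^{(0)}$ and $P^{(1)}$ for the two highest homogeneous parts of a polynomial $P$. Then $P_L^{(0)}=(y^2)^2F(\tau^2/y^2)$, where

$$F(x)=ab(x-c_s^2)^2-\tilde\eta(ax+bc_s^2).$$

**Condition (F).** At all temperatures attained by the equilibrium, $F(0)>0$, $F(1)>0$ and $F(\eta/b)\ne0$.

Since $F(c_s^2)<0$, the zeros of $F$ satisfy $0<c_-^2<c_s^2<c_+^2<1$. Moreover $F(1)>0$ forces $b>\tilde\eta$, so $c_0^2:=\eta/b<1$. The speeds $c_-,c_0,c_+,1$ are thus positive and distinct.

**3.1 Lemma.** *Let $P$ be $P_L$ or $P_T$.*

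*(i) At real zeros $\xi\ne0$ of $P^{(0)}$ we have $P^{(1)}/(dt\cdot\partial_\xi P^{(0)})>0$.*

*(ii) $P(i\xi+\lambda\,dt)\ne0$ if $\xi$ is real, $\lambda\ge0$ and $(\xi,\lambda)\ne0$.*

*Proof.* First replace $dt$ by the covector $-u$. For $P_T$ both claims are then immediate. For $P_L$ let $x_*=c_s^2+\tilde\eta/(a+b)$. Then

$$F(x_*)=-\frac{a^2\tilde\eta^2}{(a+b)^2}-(a+b)\tilde\eta c_s^2<0,$$

so $c_-^2<x_*<c_+^2$. The quotient in (i) is $(a+b)(c_\pm^2-x_*)/(2F'(c_\pm^2))>0$. For $y=ik$ with real $k\ne0$ and $\tau=i\omega|k|$,

$$P_L=|k|^4F(\omega^2)-|k|^2(\omega^2-c_s^2)-i(a+b)|k|^3\omega(\omega^2-x_*).$$

The real part is positive at $\omega=0$, negative at $\omega^2=x_*$ and positive for large $\omega$. So the argument increases by $4\pi$ along the real $\omega$-axis, and all four roots $\tau$ have negative real part. For $k=0$ the roots are $0,0,-1/a,-1/b$. This proves (ii) for $-u$.

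The covectors $dt$ and $-u$ lie in the same timelike cone. At the zeros in (i) the vector $\partial_\xi P^{(0)}$ is timelike, so the sign is the same for $dt$. For (ii) we use Gårding's theorem [20, Theorem 12.4.4]: if $P^{(0)}(N)\neq0$ and $P(i\xi+\lambda N)\ne0$ for all real $\xi$ and $\lambda>0$, then the same holds for every covector in the component of $N$ in $\{P^{(0)}\ne0\}$. ∎

We have $\operatorname{div}T_0=w(c_s^{-2}e\,u+q)$. Let $\mathsf A(z)v$ be this expression evaluated on $S=z\odot v$, and let $\mathsf B(z)v=z\cdot T_1(z\odot v)$. In the variables $\theta v=-\vartheta u+v^\perp$, the symmetric form $\mathsf A+\mathsf B$ is $w/\theta$ times

$$\begin{pmatrix}c_s^{-2}(\tau+a\tau^2)+by^2&(1+(a+b)\tau)\,y^t\\ (1+(a+b)\tau)\,y&P_T\,I+(ac_s^2-\tilde\eta+\eta)\,yy^t\end{pmatrix}.\tag{3.2}$$

The determinant of this matrix is $c_s^{-2}P_LP_T^2$. The bilinear form $T_1(S)\cdot\tilde S$ is also symmetric, and

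$$-T_1(S)\cdot S=\frac w\theta\big(2\eta|\sigma|^2+\zeta\Theta^2-ac_s^{-2}e^2-b|q|^2\big).\tag{3.3}$$

### 3.2 The reduced equations

Write $\mathcal L_X\bar g=\mathsf LX+2\,dt\odot\partial_tX$. The first-order operator $\mathsf L$ on $\Sigma$ has injective symbol, and its kernel consists of the $t$-independent Killing fields. Let $\mathsf P$ be the orthogonal projection onto this kernel, and put

$$\mathcal K\varphi=(\mathsf L^*\mathsf L+\mathsf P)^{-1}\mathsf L^*(h+2\,dt\odot v).$$

Then $\mathcal K\in\Psi^{-1}$ and $\mathcal K\varphi_X=(1-\mathsf P)X$. For a large constant $\kappa$, independent of $\varepsilon$, define

$$\Upsilon^\mu=g^{\alpha\beta}(\Gamma^\mu_{\alpha\beta}-\bar\Gamma^\mu_{\alpha\beta})+\kappa v^\mu-\kappa^2(\mathcal K\varphi)^\mu .$$

With the trace reversal $h^\dagger=h-\frac12(\operatorname{tr}h)g$, the reduced equations are

$$G+\Lambda g-T=(\nabla\odot\Upsilon)^\dagger,\qquad 2\operatorname{div}T+\kappa\partial_t\Upsilon+\kappa^2\Upsilon=0 .\tag{3.4}$$

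By the Bianchi identity they imply

$$(\Box+\operatorname{Ric})\Upsilon-\kappa\partial_t\Upsilon-\kappa^2\Upsilon=0.\tag{3.5}$$

A smooth solution of the linearization of (3.4) is called *physical* if its linearized $\Upsilon$ vanishes. It then solves the linearization of (1.1). The perturbation $\varphi_X$ is a physical solution exactly when

$$(\Box+\operatorname{Ric})X-\kappa\partial_tX-\kappa^2(1-\mathsf P)X=0.\tag{3.6}$$

**3.2 Lemma.** *For large $\kappa$, smooth solutions of (3.5) with $g=\bar g$ decay exponentially in $L^2$. So do $\varphi_X$ and $\partial_t\varphi_X$ if $X$ is a smooth solution of (3.6).*

*Proof.* We treat (3.6); for (3.5) replace $\mathsf P$ by $0$. Put $V=\partial_tX$ and $X_1=(1-\mathsf P)X$. Since $\Box+\operatorname{Ric}$ annihilates Killing fields,

$$\alpha\partial_tV+L_1V+L_2X_1+\kappa V+\kappa^2X_1=0,\qquad\partial_tX_1=(1-\mathsf P)V.$$

Here $\alpha=-\bar g^{00}>0$, and $L_1,L_2$ have the scalar principal parts $-2\bar g^{0j}\nabla_j$ and $-\bar g^{jk}\nabla_j\nabla_k$. The matrix $\bar g^{jk}$ is positive because $\partial_t$ is timelike; we use it to define $\|\nabla X_1\|_0$. Let

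$$\mathcal H=\langle\alpha V,V\rangle+\|\nabla X_1\|_0^2+\kappa^2\|X_1\|_0^2 .$$

For large $\kappa$, and with $C$ independent of $\kappa$,

$$\mathcal H'\le-2\kappa\|V\|_0^2+C\mathcal H,\qquad\langle\alpha V,X_1\rangle'\le C\|V\|_0^2-\tfrac12\big(\|\nabla X_1\|_0^2+\kappa^2\|X_1\|_0^2\big).$$

For small fixed $\delta$, the quantity $\mathcal H+\delta\kappa\langle\alpha V,X_1\rangle$ is equivalent to $\mathcal H$, and its derivative is at most $(C-c\kappa)\mathcal H$. Finally, $\mathcal H$ controls $\|\varphi_X\|_0^2$, and $\partial_tX$ also solves (3.6). ∎

Data $D$ near $\bar D$ determine data $\iota(D)=W(0)\in H^s$ for (3.4). We take the lapse and shift of $\bar g$ and determine $\partial_tg_{0\mu}$ from $\Upsilon=0$. The map $\iota$ is smooth and independent of $\varepsilon$. If $D$ satisfies the constraints, the first equation in (3.4) gives $\partial_t\Upsilon=0$ at $t=0$. By (3.5), $\Upsilon$ then vanishes and we obtain a solution of (1.1). In the same way $d\iota$ maps smooth solutions of the linearized constraints to data of physical solutions.

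**3.3 Lemma.** *A physical solution $\varphi$ which induces the same linearized data $D'$ as some $\varphi_X$ equals $\varphi_{\tilde X}$ for a solution $\tilde X$ of (3.6).*

*Proof.* The data $D'$ of $\varphi_X$ depend only on $X|_{t=0}$. Solve (3.6) with $\tilde X=X$ at $t=0$, choosing $\partial_t\tilde X$ so that the components $h_{0\mu}$ of $\varphi$ and $\varphi_{\tilde X}$ agree there. Both perturbations satisfy $\Upsilon=0$, so their Cauchy data for (3.4) coincide. Uniqueness follows from (H), which is verified next. ∎

### 3.3 High frequencies

**3.4 Proposition.** *If $\kappa$ is large and then $\varepsilon$ is small, (3.4) has the form (2.1) and satisfies (H) and (D$_\infty$).*

*Proof.* After trace reversal of the first equation, the principal symbol is block triangular. Up to constant factors its diagonal blocks are $g^{-1}(\xi,\xi)I_{10}$ and $\varepsilon\mathsf B(\xi)$. The characteristic set consists of the four cones $\tau^2=c_j^2y^2$ with $c_j=c_-,c_0,c_+,1$. Each yields two real roots $\xi_0$ with respect to $dt$. They are non-zero because $\partial_t$ is close to $\psi$ and $\tau\neq0$ on the cones. By (3.2) the multiplicities $1,2,1,10$ equal the dimensions of the kernels. This proves (H).

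Consider a formal solution $e^{i\omega\Phi}((\hat h,\hat v)+O(\omega^{-1}))$ and put $k=d\Phi$. The frequency $\nu=|\partial_t\Phi|$ is comparable to $|k|$. It is constant along rays because the equilibrium is stationary. It suffices to find a current $\mathcal J$ parallel to the rays, quadratic in the amplitude and homogeneous of degree one in $k$, with $\mathcal J^0$ positive definite and

$$\operatorname{div}\mathcal J\le-c\mathcal J^0 .$$

Then $\nu\mathcal J^0$ defines the form $G_j$.

*The light cone.* After complex conjugation we may assume that $k$ is future directed, so that $\partial_t\Phi=-\nu$. Up to terms of order zero the linearized metric equation is

$$\Box h=-2\kappa\nabla\odot v-2\varepsilon T_1(S)^\dagger .\tag{3.7}$$

Put $\mathcal D=2\nabla_k+\operatorname{div}k$, $\hat S=k\odot\hat v-\frac\nu2\hat h$ and $\hat\Upsilon=k\cdot\hat h^\dagger$. From (3.7) and (3.5),

$$\mathcal D\hat h=-2\kappa\,k\odot\hat v-2\varepsilon T_1(\hat S)^\dagger,\qquad\mathcal D\hat\Upsilon=-\kappa\nu\hat\Upsilon .$$

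Using a fixed smooth right inverse of $\hat h\mapsto\hat\Upsilon$, decompose

$$\hat h=2k\odot X+h^{TT}+O(\hat\Upsilon/\nu),$$

where $h^{TT}$ is trace-free and orthogonal to $k$ and $u$. Since $\mathsf B(k)$ is invertible, the principal part of the fluid equation determines $\hat v$ from $\hat h$. If $\hat\Upsilon=0$, it reads $k\cdot T_1(\hat S)=0$. It is then solved by $\hat v=\nu X$, for which $T_1(\hat S)=w\eta\theta\nu h^{TT}$. Hence in general

$$\mathcal D\hat h=-\kappa\nu\,(2k\odot X)-2\varepsilon w\eta\theta\nu\,h^{TT}+O(\hat\Upsilon).\tag{3.8}$$

The middle term is Hawking's damping.

Put $x_1=\nu|X|$, $x_2=|h^{TT}|$ and $x_3=|\hat\Upsilon|/\nu$. Contract (3.8) with the complex conjugate of $h^{TT}$, using $\bar g$. Since $\nabla_kk=0$, all terms with a factor $k$ drop out. No connection term arises, because the Lorentzian and Riemannian norms agree on $h^{TT}$. Together with the $X$-component of (3.8) and the equation for $\hat\Upsilon$, we get

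$$\begin{aligned}\operatorname{div}(x_1^2k)&\le\nu\big(-(\kappa-C_0)x_1^2+Cx_1(x_2+x_3)\big),\\ \operatorname{div}(x_2^2k)&\le\nu\big(-2\varepsilon w\eta\theta\,x_2^2+Cx_2x_3\big),\\ \operatorname{div}(x_3^2k)&\le-\nu(\kappa-C_0)x_3^2 .\end{aligned}$$

Here $C_0$ depends only on the equilibrium, while $C$ may depend on $\kappa$ and $\varepsilon$. Take $\kappa>C_0$ and $\mathcal J=(x_1^2+M_2x_2^2+M_3x_3^2)k$ with $1\ll M_2\ll M_3$.

*The fluid cones.* Now $k$ is not null. So $\Upsilon$ vanishes to all orders by (3.5), and the linearized equation $\operatorname{div}T=0$ holds. By (3.7), $\hat h=0$ and the next amplitude of $h$ is $O(|\hat v|/|k|)$, uniformly for $\varepsilon\le1$. The symmetry of $T_1$ gives

$$\operatorname{div}\operatorname{Im}\big(T_1(\nabla\odot v)\,\overline v\big)=\operatorname{Im}\big(\overline v\cdot\operatorname{div}T_1(\nabla\odot v)\big).$$

Insert the fluid equation and compare the coefficients of $\omega$. For $\mathcal J=\frac12(\partial_k\mathsf B)(k)[\hat v]$ we find

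$$\operatorname{div}\mathcal J=-\varepsilon^{-1}\mathsf A(k)[\hat v]+O(|k||\hat v|^2),$$

again uniformly in $\varepsilon$. Differentiating $\mathsf B(k)\hat v=0$ along the cone shows that $\mathcal J$ is parallel to the rays.

On $\ker\mathsf B(k)$ the pair $(\mathsf A(k)[\hat v],2\mathcal J^0)$ is a non-zero real multiple of $|\hat v|^2(P^{(1)},dt\cdot\partial P^{(0)})$, where $P$ is the polynomial of the cone. For $P_T$ this is read off from (3.2). For $P_L$ it follows by differentiating the determinant of (3.2), since the adjugate of $\mathsf B(k)$ has rank one with range $\ker\mathsf B(k)$. By Lemma 3.1(i), the forms $\mathsf A(k)[\hat v]$ and $\mathcal J^0$ are definite of the same sign. For small $\varepsilon$, either $\mathcal J$ or $-\mathcal J$ is therefore the required current. ∎

We fix $\kappa$ and identify linear solutions with their data $W(0)$. Proposition 2.1 applies. By Lemma 3.2, all elements of $\mathcal X_0\oplus\mathcal X_+$ are physical, and all physical pure gauge solutions lie in $\mathcal X_-$.

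### 3.4 The entropy

For arbitrary fields $(g,\psi)$, not necessarily solutions, put $Z=G+\Lambda g-T_0$. Since $\operatorname{div}(p\psi)=T_0\cdot S$, the Bianchi identity gives

$$\operatorname{div}\big(p\psi-(G+\Lambda g)\psi\big)=-Z\cdot S .\tag{3.9}$$

With $\psi=Nn+\beta$ and $\beta$ tangential, the flux of this current through $\Sigma_t$ is

$$\hat{\mathcal S}(\gamma,K,N,\beta)=\int\big(N(E+p(\theta))+J(\beta)\big)d\mu_\gamma,\qquad\theta=(N^2-|\beta|^2)^{-1/2}.$$

The gradient of the integrand with respect to $(N,\beta)$ is $Z(n,\cdot)$. Its Hessian is $\mathsf A(-n)$, which is positive definite by (3.2) and $c_s<1$. The critical point is $\psi_*$, and the critical value of $\hat{\mathcal S}$ is $\mathcal S(\gamma,K)$.

Both $Z$ and $S$ vanish at the equilibrium. By (3.9), the first variation of $\hat{\mathcal S}$ on $\Sigma_t$ is independent of $t$ for *every* perturbation $\varphi$. Cutting $\varphi$ off in time shows that it vanishes. So the equilibrium is critical for $\hat{\mathcal S}$ and for $\mathcal S$. Let $\mathcal E_t(\varphi)$ be minus the second variation of $\hat{\mathcal S}$ on $\Sigma_t$, and let $Z(\varphi)$ be the linearization of $Z$.

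**3.5 Lemma.** *Let $\varphi$ be a smooth perturbation inducing $(\gamma',K')$ on $\Sigma_0$.*

*(i) $\frac d{dt}\mathcal E_t(\varphi)=2\int_{\Sigma_t}Z(\varphi)\cdot S(\varphi)\,dx$.*

*(ii) $Q(\gamma',K')=\mathcal E_0(\varphi)+\int_{\Sigma_0}\mathsf A(-n)^{-1}[Z(\varphi)(n,\cdot)]\,d\mu$.*

*(iii) If $Z(\varphi)=S(\varphi)=0$, then $\varphi$ is in the radical of every $\mathcal E_t$, and $(\gamma',K')$ is in the radical of $Q$. This applies to every $\varphi_X$.*

*(iv) $m<\infty$.*

*Proof.* Statement (i) is the second variation of (3.9), and (ii) is completion of the square in $(N',\beta')$. For (iii), polarize (i): the pairing of $\varphi$ with any perturbation is constant in $t$. It vanishes because that perturbation can be cut off in time. Then polarize (ii).

For (iv), consider the gauge direction generated by $fn+Y$ with $Y$ tangential. The map $(f,Y)\mapsto(\operatorname{tr}K',\operatorname{div}\gamma')$ is elliptic, with principal part $(\Delta f,\operatorname{div}\mathcal L_Y\bar\gamma)$. Its range has finite codimension. So it suffices to consider pairs with $\operatorname{tr}K'=0$ and $\operatorname{div}\gamma'=0$. For these, (ii) with $N'=0$, $\beta'=0$ gives

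$$\begin{aligned}Q\ge{}&\int\Big(N\big(|K'|^2+\tfrac14|\nabla\gamma'|^2-\tfrac14|\nabla\operatorname{tr}\gamma'|^2\big)+K'\cdot\nabla_\beta\gamma'\Big)d\mu\\&+c\|E'\|_0^2-C(\|\gamma'\|_1+\|K'\|_0)\|\gamma'\|_0 .\end{aligned}$$

Moreover $2E'=-\Delta\operatorname{tr}\gamma'$ up to terms of order zero in $\gamma'$ and $K'$. Hence for each $\delta>0$,

$$\|\operatorname{tr}\gamma'\|_1\le\delta\|E'\|_0+C_\delta(\|\gamma'\|_0+\|K'\|_{-1}).$$

As $|\beta|<N$, we obtain

$$Q\ge c(\|\gamma'\|_1^2+\|K'\|_0^2)-C(\|\gamma'\|_0^2+\|K'\|_{-1}^2).$$

Rellich's theorem gives (iv). ∎

For a physical solution $Z(\varphi)=\varepsilon T_1(S)$. Put $Y=(e,q)$. By (3.3),

$$\tfrac d{dt}\mathcal E_t\le-\varepsilon\big(c_2\|S(t)\|_0^2-C_2\|Y(t)\|_0^2\big),\qquad 0\le Q-\mathcal E_0\le C\varepsilon^2\|S(0)\|_0^2,\tag{3.10}$$

with constants independent of $\varepsilon$. For complex solutions we use the Hermitian extensions of these forms.

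### 3.5 Counting the growing modes

The next proposition replaces the missing H-theorem.

**3.6 Proposition.** *For each $\delta>0$ there is $R>0$ such that, for all small $\varepsilon$, every physical solution has the following properties.*

*(i) For all $t_1<t_2$,*

$$\int_{t_1}^{t_2}\|Y\|_0^2\,dt\le\delta\int_{t_1-R\varepsilon}^{t_2+R\varepsilon}\|S\|_0^2\,dt .$$

*(ii) If $S=e^{\lambda t}\hat S(x)\ne0$, then $\varepsilon\operatorname{Re}\lambda<\delta$.*

*Proof.* We first derive scalar equations for the gauge invariant tensor $S$. Take $\hbar=\varepsilon$. The linearized conservation law is

$$w(c_s^{-2}e\,u+q)+\varepsilon\operatorname{div}T_1(S)=0.\tag{3.11}$$

By (3.1), $(2S,0)$ solves the linearized Einstein equations, with viscous term $\varepsilon T_1(\partial_tS)$. These two facts give

$$F_1(x,\varepsilon\nabla)S=\varepsilon O_0(S),\qquad F_2(x,\varepsilon\nabla)S=\varepsilon O_1(S).$$

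Here $F_1$ is the symbol of (3.11) with frozen coefficients, and $F_2$ is the principal symbol of the linearized Einstein tensor.

For a symbol $\ell(x,z)$ of degree $N$, write $\ell S\equiv0$ if $\ell=C_1F_1+C_2F_2$ with polynomials $C_j$ of degree at most $N-j$. Then

$$\ell(x,\varepsilon\nabla)S=\varepsilon O_{N-1}(S).\tag{3.12}$$

Put $d=\theta\,y\cdot S^\perp$. The components of $F_1$ give

$$(1+a\tau)e+bc_s^2\,y\cdot q\equiv0,\qquad(1+b\tau)q+a\,y\,e-2\eta d-(\zeta-\tfrac23\eta)y\,\Theta\equiv0 .\tag{3.13}$$

The components $G(u,u)$, $\operatorname{Ric}(u,u)$ and $\operatorname{Ric}(u,\cdot)^\perp$ give

$$\begin{gathered}y\cdot d-y^2\Theta\equiv0,\qquad y^2e-\tau\,y\cdot q+(\tau^2-c_s^2y^2)\Theta\equiv0,\\ 2\tau(d-y\Theta)-y^2q+y\,(y\cdot q)\equiv0.\end{gathered}\tag{3.14}$$

Contract the second relation in (3.13) with $y$ and eliminate $y\cdot d$. We obtain

$$\begin{pmatrix}1+a\tau&bc_s^2&0\\ ay^2&1+b\tau&-\tilde\eta y^2\\ y^2&-\tau&\tau^2-c_s^2y^2\end{pmatrix}\begin{pmatrix}e\\ y\cdot q\\ \Theta\end{pmatrix}\equiv0 .$$

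The determinant is $P_L$, and the three relations have degrees $1,2,2$. By Cramer's rule, $P_Le\equiv0$ and $P_L\Theta\equiv0$ in degree $4$, and $P_L\,y\cdot q\equiv0$ in degree $5$. Next multiply the second relation in (3.13) by $\tau$ and use the last one in (3.14):

$$P_Tq+y\,(\eta\,y\cdot q+a\tau e-\tilde\eta\tau\Theta)\equiv0 .$$

Thus $P=P_LP_T$ satisfies $P\,(e,q,\Theta)\equiv0$ in degree $6$, and $Pd\equiv0$ in degree $7$ by (3.13). The components $\operatorname{Ric}^\perp$ express $(\tau^2-y^2)S^\perp$ through $y\odot d$ and quadratic multiples of $e,q,\Theta$. With $\tilde P=(\tau^2-y^2)P$, we conclude from (3.12) that

$$P(x,\varepsilon\nabla)Y=\varepsilon O_5(S),\qquad\tilde P(x,\varepsilon\nabla)S=\varepsilon O_7(S).\tag{3.15}$$

(i) Let $\phi(t)$ equal $1$ on $[t_1,t_2]$, with support in $I=[t_1-R\varepsilon,t_2+R\varepsilon]$ and $|\varepsilon^j\phi^{(j)}|\le C_jR^{-j}$. Write $\|S\|_I$ for the norm in $L^2(I\times\Sigma)$. By (3.15) and the Leibniz rule,

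$$P(x,\varepsilon\nabla)(\phi Y)=\sum_kO_5(f_k),\qquad\|f_k\|\le C(\varepsilon+R^{-1})\|S\|_I .$$

By Lemma 3.1 and the distinctness of the speeds, $P(x,i\xi)$ satisfies the hypotheses of Lemma 2.3 for every $r>0$. By (3.11), $\phi Y$ equals $\ell(x,\varepsilon\nabla)(\phi S)$ up to an error of norm $C(\varepsilon+R^{-1})\|S\|_I$, where $\ell$ is linear and homogeneous. The norm of $\operatorname{Op}_\varepsilon(\chi_r)\ell(x,\varepsilon\nabla)$ is at most $Cr+o(1)$ as $\varepsilon\to0$. Therefore

$$\|\phi Y\|\le\big(Cr+C_rR^{-1}+o(1)\big)\|S\|_I .$$

Choose $r$, then $R$, then $\varepsilon$.

(ii) Suppose $\varepsilon\operatorname{Re}\lambda\ge\delta$. Now take $\hbar=1/\operatorname{Re}\lambda$ and $\varrho=\hbar/\varepsilon\le1/\delta$. The polynomials

$$P_\varrho(x,\xi)=\varrho^8\tilde P\big(x,(i\xi+dt)/\varrho\big)$$

extend to a compact family over $\varrho\in[0,1/\delta]$. They have no real zeros, by Lemma 3.1(ii) and the hyperbolicity of $\tau^2-y^2$ and $\tilde P^{(0)}$. Their two highest parts are $\tilde P^{(0)}(\xi)$ and $-i(dt\cdot\partial\tilde P^{(0)}+\varrho\tilde P^{(1)})(\xi)$. At the real zeros of $\tilde P^{(0)}$ we have $dt\cdot\partial\tilde P^{(0)}\ne0$ and $\tilde P^{(1)}/(dt\cdot\partial\tilde P^{(0)})\ge0$. So Lemma 2.3 applies with $r=0$.

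By (3.15), the function $f=e^{-t/\hbar}S$ satisfies $P_\varrho(x,-i\hbar\nabla)f=\hbar O_7(f)$. Since $|f|$ is independent of $t$, Lemma 2.3 with a fixed cut-off in time gives $\|\hat S\|_0\le C\hbar\|\hat S\|_0$. As $\hbar\le\varepsilon/\delta$, this is impossible for small $\varepsilon$. ∎

**3.7 Theorem.** *For small $\varepsilon$ we have $\dim\mathcal X_+=m$. The map $\varphi\mapsto S(\varphi)$ is injective on $\mathcal X_+$ and vanishes on $\mathcal X_0$. If the equilibrium is non-degenerate, then $\mathcal X_0=0$.*

*Proof.* Fix $\delta=c_2/(4C_2)$ and the corresponding $R$ from Proposition 3.6.

*Injectivity.* Let $\varphi\in\mathcal X_+$ have $S=0$. By (3.1), $\partial_t\varphi$ is a physical pure gauge solution, so it lies in $\mathcal X_-$. Hence $\partial_t\varphi=0$ and $\varphi=0$.

*The space $\mathcal X_0$.* The solutions in $\mathcal X_0$ with $S=0$ form an invariant subspace, which lies in the radical of $\mathcal E_t$. Suppose it is a proper subspace, and let $\varphi$ represent an eigenvector of the quotient. Then $S=e^{\lambda t}\hat S\ne0$ with $\lambda\in i\mathbb R$, and $\mathcal E_t(\varphi)$ is constant. Proposition 3.6(i) on long intervals gives $\|Y\|_0^2\le\delta\|S\|_0^2$, which contradicts (3.10). So $S=0$ on $\mathcal X_0$.

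Now let the equilibrium be non-degenerate and $\varphi\in\mathcal X_0$. By Lemma 3.5(iii) there is $X$ such that $\varphi-\varphi_X$ has $\gamma'=K'=0$. For this difference, $Z(n,\cdot)=0$ gives $(N',\beta')=0$. Then $S(n,\cdot)=0$ gives $(\nabla_n\psi)'=0$. By Lemma 3.3, $\varphi\in\mathcal X_-$, so $\varphi=0$.

*The bound $\dim\mathcal X_+\le m$.* Otherwise the complexification of $\mathcal X_+$ has an invariant subspace $\mathcal V$ of dimension $m+1$. Let $\Gamma$ be twice the real part of the trace of $L$ on $\mathcal V$. By Proposition 3.6(ii), $\varepsilon\Gamma\to0$ as $\varepsilon\to0$. For $\varphi\in\mathcal V$ put

$$\mathcal F(t)=\int_{-\infty}^t\|S\|_0^2\,d\tau .$$

Then $\mathcal F(0)$ defines a Hermitian inner product on $\mathcal V$. With respect to it, $L+L^*$ represents the non-negative form $\|S(0)\|_0^2$ and has trace $\Gamma$. Hence $\|S(0)\|_0^2\le\Gamma\mathcal F(0)$, and by time translation $\mathcal F'\le\Gamma\mathcal F$. In particular $\mathcal F(R\varepsilon)\le2\mathcal F(0)$ for small $\varepsilon$. Integrating (3.10) from $-\infty$ and using Proposition 3.6(i), we get for $\varphi\ne0$

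$$Q(\gamma',K')\le-\varepsilon\big(c_2-2C_2\delta-C\varepsilon\Gamma\big)\mathcal F(0)<0 .$$

So $Q$ is negative definite on a space of dimension $m+1$, a contradiction.

*The bound $\dim\mathcal X_+\ge m$.* Fix an $m$-dimensional normed space of smooth pairs $(\gamma',K')$ on which $Q$ is negative definite. Complete each pair to linearized data $D'$ as follows. Take $\psi'=\psi_*'$, and choose $(\nabla_n\psi)'$ so that $T_1(S)(n,\cdot)=0$; this is possible because $\mathsf B(n)$ is invertible. These data do not depend on $\varepsilon$ and satisfy the linearized constraints for all $\varepsilon$. The physical solution $\varphi$ with data $d\iota(D')$ has $\mathcal E_0(\varphi)=Q(\gamma',K')$, by Lemma 3.5(ii).

If $\dim\mathcal X_+<m$, some pair of norm one gives $\varphi\in\mathcal X_-\oplus\mathcal X_0$. Then $S$ and $\mathcal E_t$ decay exponentially as $t\to\infty$. By (3.10) and Proposition 3.6(i),

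$$Q(\gamma',K')\ge\varepsilon\int_0^\infty\big(c_2\|S\|_0^2-C_2\|Y\|_0^2\big)dt\ge-\varepsilon c_2\int_{-R\varepsilon}^0\|S\|_0^2\,dt .$$

Now $\varphi$ solves the linearizations of the first equation in (3.4) and of $\varepsilon^{-1}\operatorname{div}T=0$. The principal part of this system is independent of $\varepsilon$ and satisfies (H), as in Proposition 3.4. Its other coefficients are $O(1/\varepsilon)$. The energy estimate gives $\|S(t)\|_0\le Ce^{C|t|/\varepsilon}$. Hence $Q(\gamma',K')\ge-C_R\varepsilon^2$. For small $\varepsilon$ this contradicts the negative definiteness of $Q$ on the fixed space. ∎

## 4 Proof of Theorem 1.1

Finiteness of $m$ is Lemma 3.5(iv). Fix $\varepsilon$ so small that Proposition 3.4 and Theorem 3.7 apply.

*The manifold of data.* The map $D\mapsto(E,J)-T(n,\cdot)\in H^{s-1}$ is smooth. The derivative of $(E,J)$ has surjective principal symbol in the sense of Douglis and Nirenberg. The derivative of $T(n,\cdot)$ takes values in $H^s$, so it is compact. The derivative of the whole map therefore has closed range of finite codimension. Varying $\nabla_n\psi$ alone shows that the range contains the dense subspace $H^s$, because $\mathsf B(n)$ is invertible. So the derivative is onto, and $\mathcal C^s$ is a smooth manifold near $\bar D$.

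Let $\varphi\in\mathcal X_+$ have linearized data $D'$. Then $D'$ is tangent to $\mathcal C^s$, and Lemma 3.3 gives

$$d\iota(D')-\varphi\in\mathcal X_-,\qquad S(d\iota(D'))=S(\varphi).\tag{4.1}$$

Thus $D\mapsto\iota(D)_+$ is a submersion from $\mathcal C^s$ to $\mathcal X_+$ at $\bar D$.

*Statements (i) and (ii).* Let the equilibrium be non-degenerate. Then $\mathcal X_0=0$ and Proposition 2.2 applies. Define

$$\mathcal W=\{D:\ \iota(D)_+=\Xi(\iota(D)_-)\}.$$

Use $\iota(D)_+$ as part of a coordinate system on $\mathcal C^s$. By (2.4), the defining equation is a fixed point equation for a contraction in this coordinate. So $\mathcal W$ is a Lipschitz graph of codimension $\dim\mathcal X_+=m$.

For $D\in\mathcal W$, Proposition 2.2(i) gives a global solution of (3.4), hence of (1.1), satisfying (1.2). Along a future causal geodesic $x(\cdot)$, the quantity $\nu=-g(\dot x,\partial_t)$ is comparable to $|\dot x|$ and to $\dot t$. It satisfies $\dot\nu=-\frac12(\partial_tg)(\dot x,\dot x)$, so $|d\nu/dt|\le Ce^{-ct}\nu$. Therefore $\dot t$ is bounded and the geodesic is complete.

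By Theorem 3.7 and analyticity in $t$, the expression $\sup_{[0,1]\times\Sigma}|S(\varphi)|$ is a norm on $\mathcal X_+$. Since $H^{s-1}\subset L^\infty$, Proposition 2.2(ii) gives for $D\notin\mathcal W$

$$\sup_{[t_*,t_*+1]\times\Sigma}|S|\ge c\rho-C\rho^2 .$$

Fix $\rho$ small and then choose $\mathcal U$ so that $\|\iota(D)\|_s\le\rho^2$ on it. This proves (ii).

*Statement (iii).* We use the bootstrap of Guo and Strauss [16]. Let $\lambda$ be an eigenvalue of maximal real part $\lambda_0>0$. Let $\varphi\ne0$ be the real part of a corresponding mode, with linearized data $D'$. Take a smooth curve $D_\delta$ in $\mathcal C^s$ through $\bar D$ with tangent $D'$. Then $\iota(D_\delta)=\delta V+O(\delta^2)$ with $V=d\iota(D')$, and $\|e^{tL}V\|_s\le Ce^{\lambda_0t}$ by (4.1).

Put $\rho(t)=\delta e^{\lambda_0t}$, and suppose that $\|W(t)\|_s\le M\rho(t)$ on some initial interval on which $M\rho$ is small. Since $\|e^{tL}\|\le Ce^{3\lambda_0t/2}$, Duhamel's formula gives

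$$\|W(t)-\delta e^{tL}V\|_{s-1}\le C(1+M^2)\rho(t)^2 .$$

The damping estimate (2.2) then gives $\|W(t)\|_s\le C\rho(t)+C(1+M^2)\rho(t)^2$. For large fixed $M$ the assumption thus persists until $\rho(t)$ reaches any sufficiently small $\rho_1$ independent of $\delta$. On the last unit time interval, (4.1) yields $\sup|S|\ge c\rho_1-C\rho_1^2$. This completes the proof. ∎

## 5 A class of examples: static universes

Let the equilibrium be static, $\bar g=-N^2dt^2+\bar\gamma$ with $N=1/\theta$. As $\mathcal S$ is even in $K$, we have $Q=Q_1(\gamma')+Q_2(K')$. Here $-Q_1$ is the Hessian of

$$\mathcal S(\gamma,0)=\int_\Sigma\mathsf s\big(\tfrac12R_\gamma-\Lambda\big)\,d\mu_\gamma,$$

where $\mathsf s$ is the entropy density as a function of the energy density.

**5.1 Proposition.** *For a static equilibrium, $m$ is one plus the Morse index of $Q_1$. The equilibrium is non-degenerate exactly when the radical of $Q_1$ consists of the tensors $\mathcal L_Y\bar\gamma$. In particular, under (F) and for small $\varepsilon$, every static closed thermal equilibrium is nonlinearly unstable.*

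*Proof.* Lemma 3.5(ii) gives

$$Q_2=\int N\big(|K'|^2-(\operatorname{tr}K')^2+w^{-1}|\operatorname{div}K'-d\operatorname{tr}K'|^2\big)d\mu .$$

This is negative for $K'=\bar\gamma$ and positive definite on trace-free tensors. The gauge direction of $f(x)\partial_t$ has $\gamma'=0$ and $N\operatorname{tr}K'=\operatorname{div}(N^2\nabla f)$. So every $K'$ with $\int N\operatorname{tr}K'\,d\mu=0$ is trace-free modulo gauge. Modulo gauge, $Q_2$ is thus positive definite on a hyperplane and has a negative direction. It therefore has index one and trivial radical. The last claim follows from Theorem 1.1(iii). ∎

An Einstein static universe has constant temperature and $\Sigma=\mathbb S^3/\Gamma$ of constant curvature. By scaling we take the curvature to be one, so that $w=2$ and $\Lambda=p+1$. The conformal part of the next computation is due to Gibbons [13].

**5.2 Proposition.** *For an Einstein static universe, $m-1$ is the number of eigenvalues $\mu$ of $-\Delta$ on $\Sigma$, counted with multiplicity, that satisfy $3<\mu<3+c_s^{-2}$. It is non-degenerate unless $3+c_s^{-2}$ is an eigenvalue.*

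*Proof.* From $\mathsf s'=1/\theta$ and $\mathsf s''=-c_s^2/(\theta w)$ we get

$$\theta Q_1=-\Big(\int(\tfrac12R_\gamma-1)\,d\mu_\gamma\Big)''+\frac{c_s^2}8\int(R')^2d\mu .$$

Modulo gauge, $\gamma'=h+4f\bar\gamma$ with $h$ trace-free and divergence-free. The two parts are $Q_1$-orthogonal, and

$$\theta Q_1(h)=\tfrac14\int(|\nabla h|^2+2|h|^2)\,d\mu .$$

If $-\Delta f=\mu f$, the curve $(1+\lambda f)^4\bar\gamma$ has $R'=8(\mu-3)f$, and

$$\theta Q_1(4f\bar\gamma)=8(\mu-3)\big(c_s^2(\mu-3)-1\big)\|f\|_{L^2}^2 .$$

This is positive for $\mu=0$. The next possible eigenvalue is $\mu=3$, where $f\bar\gamma=-\nabla^2f$ is a gauge direction. ∎

On $\mathbb S^3$ the eigenvalues are $j(j+2)$, with multiplicity $(j+1)^2$. The codimension of $\mathcal W$ is therefore $1$ for $c_s^2>1/5$, it is $10$ for $1/12<c_s^2<1/5$, it is $26$ for $1/21<c_s^2<1/12$, and so on.

*Proof of Corollary 1.2.* Only the last claim remains. The reduced equations are equivariant under $SO(4)$, which acts trivially on the line $\mathcal X_+$. So the growing mode has $q=0$, $\sigma=0$, and spatially constant $e$ and $\Theta$. If $\Theta=0$, then (3.11) reduces to $e+\varepsilon a\nabla_ue=0$, which has no growing solution. Hence $\Theta\ne0$. By Proposition 2.2(ii), $|\Theta|\ge c\rho-C\rho^2>0$ on all of $\Sigma_{t_*}$. ∎

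**5.3 Example.** Non-degenerate equilibria need not be homogeneous. On the lens space $L(5,2)$ the eigenvalue $8$ is simple, with eigenfunction $|z_1|^2-|z_2|^2$. Start from an Einstein universe with $c_s^2=1/5$ and replace $p$ by $p+\alpha(\theta-\bar\theta)^2+\alpha_1(\theta-\bar\theta)^4$. Static equilibria are the critical points of

$$\int N\big(\tfrac12R_\gamma-\Lambda+p(1/N)\big)\,d\mu_\gamma .$$

Restrict this functional to the slice $\operatorname{div}_{\bar\gamma}\gamma=0$, which is transversal to the orbits of the diffeomorphism group. There its Hessian is elliptic. At $\alpha=0$ it has a one-dimensional kernel, along which $\theta$ varies.

Lyapunov–Schmidt reduction gives a function $I(\alpha,x)$ of one real variable $x$, with $I_x=xH(\alpha,x)$, $H(0,0)=0$ and $H_\alpha(0,0)\ne0$. The parameter $\alpha_1$ shifts the coefficient of $x^4$ in $I(0,x)$, so we can arrange that $H(0,\cdot)$ vanishes to finite order. On the curve $H=0$ we then have $I_{xx}=xH_x\ne0$ for small $x\ne0$. By Proposition 5.1, these points are non-degenerate equilibria with non-constant temperature.
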